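\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Curves that survive deformation]{Curves and sheaves that survive the
deformation of a Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Wilson, the K\"ahler cone of a Calabi--Yau threefold can jump
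under deformation only in the presence of a family of curves parametrized by
an elliptic curve. We prove a counterpart for arbitrary curves, for stable
pairs and for stable sheaves. A connected component of the moduli space whose
topological Euler characteristic is not zero survives every deformation of the
threefold. Nothing is assumed about its singularities, its nilpotents or its
Donaldson--Thomas invariant. If only finitely many objects survive, their
number, counted with multiplicity, is at least the absolute value of that
Euler characteristic. The proof patches the local gradient structures of the
relative moduli space into a completed $\cD$-module, and then applies
A'Campo's theorem on the Lefschetz number of the monodromy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

When a Calabi--Yau threefold $X_0$ is deformed, some of its curves move with
it and others disappear. Wilson \cite{W} proved that the K\"ahler cone stays
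constant under small deformations unless $X_0$ contains a quasi-ruled surface
over an elliptic curve. For a smooth surface ruled over an elliptic curve, all
the rulings do disappear.

For arbitrary curves, the general criterion for survival has been the virtual
number. Each connected component $Z$ of the Hilbert scheme carries a
deformation invariant integer \cite{Th}, and $Z$ cannot disappear if this
integer is not zero. It equals the Euler characteristic of $Z$ weighted by
Behrend's function \cite{Be}. So a \emph{smooth} component can disappear only
if $\chi(Z)=0$, as in Wilson's example. On a singular or non-reduced component
the weights may cancel, and the virtual number then says nothing. The
unweighted number $\chi(Z)$ is not a deformation invariant.

We ask whether a component that disappears must nevertheless have $\chi(Z)=0$.
We show that it must, for three kinds of objects:

1) Subschemes of dimension at most one.

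2) Stable pairs in the sense of \cite{PT}.

3) Gieseker stable sheaves, when there are no strictly semistable sheaves with
the given Hilbert polynomial and there is a universal sheaf.

\subsection{The setting}

A Calabi--Yau threefold is here a smooth connected complex projective
threefold with trivial canonical bundle and $H^1(\cO)=0$. Let
\[
X\rightarrow B
\]
be a smooth projective family of them over a smooth curve, and let $t$ be a
local parameter at $0\in B$. Let
\[
M\rightarrow B
\]
be the relative moduli space of objects of type 1), 2) or 3) with fixed
Hilbert polynomial. It is projective over $B$.

Let $Z$ be a connected component of the fiber $M_0$, with its scheme
structure. Over a small disk around $0$, the connected components of $M$
correspond bijectively to those of $M_0$. We write $Z_b$ for the fiber over
$b$ of the one containing $Z$. Finally put
\[
Z^{+}=\{x\in Z:\dim T_xZ\text{ is even}\},\qquad
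Z^{-}=\{x\in Z:\dim T_xZ\text{ is odd}\},
\]
where $T_xZ$ is the Zariski tangent space. These sets are constructible. With
$\chi$ denoting the additive topological Euler characteristic, we have
$\chi(Z)=\chi(Z^+)+\chi(Z^-)$.

\subsection{The theorem}

\begin{theorem}\label{main}
i) If $\chi(Z)\neq0$, then $Z_b$ is non-empty for all $b$ near $0$. The same
holds if either of $\chi(Z^+)$, $\chi(Z^-)$ is non-zero.

ii) If $Z_b$ is a finite scheme of length $\ell\geq 0$ for all small $b\neq0$,
then
\[
|\chi(Z^+)|+|\chi(Z^-)|\leq\ell .
\]
\end{theorem}

By properness, either $Z_b\neq\emptyset$ for all small $b$ or $Z_b=\emptyset$
for all small $b\neq0$. So i) is the case $\ell=0$ of ii). Any two points of
an irreducible variety lie on an irreducible curve, so we also obtain:

\begin{corollary}
Consider a smooth projective family of Calabi--Yau threefolds over an
irreducible variety, and a relative moduli space of type 1), 2) or 3). If one
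fiber of the moduli space has a connected component with non-zero Euler
characteristic, then every fiber is non-empty.
\end{corollary}

For instance, a component without odd cohomology survives, whatever its scheme
structure. And if a curve class is effective on $X_0$ but not on the nearby
fibers, then every connected component of every Hilbert scheme of curves in
that class has Euler characteristic zero.

The theorem does not decide the fate of a component with
$\chi(Z^+)=\chi(Z^-)=0$. Both outcomes occur. Wilson's elliptic family
disappears, while the Hilbert scheme of one point survives even if
$\chi(X_0)=0$.

\subsection{Gradient schemes and vanishing cycles}

The proof rests on the fact that $M$ is locally the zero-scheme of the
relative differential of a function. For the relative Hilbert scheme at a
smooth curve this is a theorem of Clemens \cite{Cl}. For general sheaves it
comes from the shifted symplectic form of Pantev, To\"en, Vaqui\'e and Vezzosi
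\cite{PTVV}; see \cite{BBJ}, \cite{BBBJ}, and, for exact families, \cite{Pa}.
Our families need not be exact, so in \S\ref{grad} we work with closed
one-forms.

On a single oriented moduli space, the sheaves of vanishing cycles of the
local functions were patched in \cite{BBDJS} and \cite{KL}. Pridham \cite{Pr}
obtained the same sheaf by deformation quantization, and Khan, Kinjo, Park and
Safronov \cite{KKPS} constructed a relative version for exact families. The
idea of patching with the help of a square root of the virtual canonical
bundle is taken from these works. We need a different object, which sees the
way $M$ extends in the direction of $t$, and we construct it directly.

In \S\S\ref{mod}--\ref{patch} we attach to $M$ a $\cD$-module $L$ over
$\C[[t,\hbar]]$, locally generated by the exponential of the potential divided
by $\hbar$. After $\hbar$ is inverted, the de Rham cohomology of $L/t^nL$ has
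dimension at most $n\ell+O(1)$ (\S\ref{bound}). On the other hand, $L/t^nL$ is
then built from $n$ copies of $L/tL$. By theorems of Sabbah and A'Campo, the
cohomology of each copy has a monodromy operator with Lefschetz number
$\chi(Z)$ (\S\ref{mono}). In \S\ref{end} we compare the two facts and let $n$
tend to infinity.

\section{The gradient structure}\label{grad}

\subsection{Charts}

Shrinking $B$, we assume that it is affine, that $\omega_{X/B}$ is trivial,
and that
\[
M\subseteq P\times B,\qquad P=\mathbb{P}^N,
\]
with $N>\dim T_xZ$ for all $x\in Z$. Let $\hO_0$ be the completion of $\cO_P$
along $Z$. Then $\hO=\hO_0[[t]]$ is the completion of $\cO_{P\times B}$ along
$Z$. Let $I\subseteq\hO$ be the ideal of $M$, and let $J=I+(t)$ be the ideal
of $Z$. All differentials are relative to $B$. The open sets $V\subseteq P$
that we use are affine and lie in standard affine spaces, so they have
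coordinates $z_1,\ldots,z_N$. We put $\partial_i=\partial/\partial z_i$.

\begin{definition}
A \emph{chart} on $V$ is a closed one-form $\alpha=\sum a_i\,dz_i$ whose
coefficients $a_i\in\hO(V)$ generate $I$.
\end{definition}

Let $\alpha$ be any closed one-form with coefficients in $I$, and let
$H=(\partial_ia_j)$ be its Hessian matrix. At a closed point $x\in Z\cap V$
the symmetric form $H(x)$ kills $T_xZ$. So it induces a form on
$\nu_x=T_xP/T_xZ$, which we call the \emph{normal Hessian}. If $\fn_x$ is the
maximal ideal of $x$, differentiation gives an exact sequence
\[
0\rightarrow A_x\rightarrow I/\fn_xI\rightarrow\nu_x^{\vee}\rightarrow0,
\]
which defines $A_x$. Contraction with $\alpha$ maps $T_xP$ to $I/\fn_xI$, and
the composite map to $\nu_x^\vee$ is $H(x)$. By Nakayama's lemma, $\alpha$ is
a chart near $x$ if and only if

\smallskip
(a) contraction with $\alpha$ maps $T_xZ$ onto $A_x$, and

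(b) the normal Hessian at $x$ is non-degenerate.
\smallskip

Adding $dh$ with $h\in I^2$ does not affect (a). By a suitable choice of $h$
it changes the normal Hessian at $x$ by any prescribed symmetric form.

Now suppose that $\alpha$ is a chart and $h\in I^2$. Write
\[
h=\tfrac12q(a,a)=\tfrac12\sum q_{ij}a_ia_j
\]
with $q$ a symmetric matrix over $\hO(V)$. The Hessian of $\alpha'=\alpha+dh$
at $x$ is $H+HqH=(1+Hq)H$. The operator $1+Hq$ preserves the image of $H$ and
is the identity on the quotient. Therefore
\begin{equation}\label{ratio}
\det(1+qH)(x)=
\frac{\det(\text{normal Hessian of }\alpha'\text{ at }x)}
{\det(\text{normal Hessian of }\alpha\text{ at }x)} .
\end{equation}
This regular function on $Z_{red}\cap V$ depends neither on $q$ nor on the
coordinates. We denote it by $\Delta(\alpha,\alpha')$. It is a unit exactly
when $\alpha'$ is a chart.

\subsection{An oriented atlas}

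\begin{proposition}\label{atlas}
There are finitely many open sets $V_i$ covering $Z$, and charts $\alpha_i$ on
$V_i$, with the following properties on the $V_i$ and their intersections.

i) $\alpha_j-\alpha_i=dh_{ij}$, where $h_{ij}\in I^2$ and
$h_{ij}+h_{jk}=h_{ik}$.

ii) $\Delta(\alpha_i,\alpha_j)=\delta_{ij}^2$, where the $\delta_{ij}$ are
units on $Z_{red}\cap V_i\cap V_j$ and $\delta_{ij}\delta_{jk}=\delta_{ik}$.

iii) Modulo $t$ we have $\alpha_i=df_i$ and $h_{ij}=f_j-f_i$. Here
$f_i\in\cO_P(V_i)$ vanishes on $Z_{red}\cap V_i$ and has critical scheme
$Z\cap V_i$.
\end{proposition}

\begin{proof}
i) The derived stack $\mathbf{Perf}$ of perfect complexes on the fibers of
$X/B$ carries a closed relative two-form of degree $-1$
\cite[Theorems 2.5 and 2.12]{PTVV}. At a complex $\mathcal{E}$ it is, up to a
non-zero constant, the Serre duality pairing on
$\Ext^{*}(\mathcal{E},\mathcal{E})$.

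In each of our three cases $M$ carries a family of simple perfect complexes
without negative self-extensions: the ideal sheaves, the two-term complexes of
the pairs, or the stable sheaves. This family is universal at every point. For
1) and 2), see \cite[\S2]{PT} and \cite[\S4]{HT}; the condition on
determinants there is automatic for us since $H^1(\cO)=0$. So $M$ maps
smoothly to the classical truncation of $\mathbf{Perf}$. If $x\in Z$
corresponds to $\mathcal{E}$, it follows that
\begin{equation}\label{tanob}
T_xZ=\Ext^1(\mathcal{E},\mathcal{E}),\qquad
\Ext^2(\mathcal{E},\mathcal{E})^\vee\twoheadrightarrow
H^{-1}(\mathbb{L}_{M/B}|_x)=A_x .
\end{equation}

Pull the closed two-form back to $M$. We obtain a class in the first
hypercohomology of $F^2$ of the Hodge-completed derived de Rham complex of
$M/B$. That complex has a natural filtered multiplicative map to the de Rham
complex of the formal neighborhood of $M$ in $P\times B$, filtered by
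$F^p\Omega^j=I^{p-j}\Omega^j$; see \cite[\S4]{Bh}. To describe it locally,
take a semi-free resolution of $\cO_M$ over $\cO_{P\times B}$ whose generators
$\epsilon_k$ of degree $-1$ map to generators $\sigma_k$ of $I$. The map kills
everything of negative total degree and sends $d_{dR}\epsilon_k$ to
$-\sigma_k$. Completing along $Z$, we obtain a class in
\[
\HH^1\bigl(Z,\;I^2\rightarrow I\,\widehat\Omega^1\rightarrow
\widehat\Omega^2\rightarrow\cdots\bigr).
\]
On an affine cover it is represented by closed forms $\alpha_i$ with
coefficients in $I$ and a cocycle $h_{ij}\in I^2$ with
$\alpha_j-\alpha_i=dh_{ij}$.

On the first graded piece, the comparison map is the truncation
$\mathbb{L}_{M/B}\rightarrow[I/I^2\rightarrow\Omega^1|_M]$, up to sign. So the
contraction $T_xZ\rightarrow A_x$ with $\alpha_i$ is the map defined by the
underlying two-form. Up to a non-zero constant, it is Serre duality followed
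by the surjection in \eqref{tanob}. Hence (a) holds.

We are free to refine the cover and to replace $\alpha_i$ by $\alpha_i+dg_i$
and $h_{ij}$ by $h_{ij}+g_j-g_i$, with $g_i\in I^2$. In this way we achieve
(b) near any given point, which proves i). It suffices likewise to make the
adjustments for ii) and iii) near each point of $Z$.

iii) Modulo $t$, the form $\alpha_i$ vanishes at every point of $Z$, so its
periods on $Z\cap V_i$ are zero. The de Rham complex of $\hO_0(V_i)$ computes
the cohomology of $Z\cap V_i$ \cite[Chapter IV]{Ha}. So $\alpha_i=d\Phi_i$
modulo $t$, for a unique $\Phi_i\in\hO_0(V_i)$ vanishing on $Z_{red}$. By
uniqueness, $h_{ij}=\Phi_j-\Phi_i$ modulo $t$.

Choose $g_i\in I^3$ such that $\Phi_i+g_i$ is congruent modulo $t$ to some
$f_i\in\cO_P(V_i)$, and replace $\alpha_i$ by $\alpha_i+dg_i$. This does not
change the Hessians along $Z$. Now $Z\cap V_i$ is open and closed in the
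critical scheme of $f_i$, and we shrink $V_i$ to remove the rest.

ii) Define a line bundle $\mathcal{N}$ on $Z_{red}$ by assigning a local
generator $[\alpha]$ to each chart $\alpha=\alpha_i+dg$, $g\in I^2$, with the
rule $[\alpha']=\Delta(\alpha,\alpha')[\alpha]$. We first show that
$\mathcal{N}$ is a square.

The $f_i$ define a d-critical structure $s$ on $Z$ in the sense of \cite{J}.
Its canonical bundle $K_{Z,s}$ is identified with $K_P^{2}$ in each critical
chart. At a point, this identification is given by the determinant of the
normal Hessian \cite[Theorem 2.28]{J}. So by \eqref{ratio},
\[
\mathcal{N}^{\pm1}\cong K_{Z,s}\otimes K_P^{-2}.
\]
Up to a non-zero constant, $s$ is the pull-back of the d-critical structure
that \cite[Theorem 3.18]{BBBJ} puts on the moduli stack. Indeed, in a Darboux
chart the two-form is $\sum d_{dR}z_k\,d_{dR}\epsilon_k$ with
$\sigma_k=\partial_k\Phi$, and the comparison map sends it to $\pm d\Phi$. By
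the same theorem, $K_{Z,s}$ is the pull-back of
$\det\mathbb{L}_{\mathbf{Perf}/B}$, up to the square of a line bundle. This
determinant has a square root by Joyce and Upmeier \cite{JU}; see also
\cite{NO}. So $\mathcal{N}=\mathcal{R}^2$ for some line bundle $\mathcal{R}$.

Near $x\in Z$, take a chart $\alpha$ and a generator $r$ of $\mathcal{R}$.
Then $r^2=c[\alpha]$ for a unit $c$. Since $\nu_x\neq0$, there is a constant
vector field $v$ with $H(v,v)(x)\neq0$. For $h=\frac12g\,\alpha(v)^2$, formula
\eqref{ratio} gives
\[
\Delta(\alpha,\alpha+dh)=1+gH(v,v),
\]
and near $x$ we can choose $g$ to make this equal to $c$. So we may assume
that $[\alpha_i]=r_i^2$ for generators $r_i$ of $\mathcal{R}$, and we put
$\delta_{ij}=r_j/r_i$. Finally we repeat the adjustment made for iii), which
does not disturb ii).
\end{proof}

The rest of the proof uses nothing about $M$ except Proposition \ref{atlas}
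and the fact that $Z$ is projective.

\section{The module of a chart}\label{mod}

\subsection{Completed $\cD$-modules}

Put
\[
S=\C[[t,\hbar]],\qquad\fm=(t,\hbar),\qquad K=\C((\hbar)),\qquad
\cD=\cD_P[[t,\hbar]],
\]
where $\cD_P$ is the sheaf of algebraic differential operators. We use the
standard facts about completions of this kind, along a central ideal; compare
\cite[\S3]{Ber} and \cite[Chapter 1]{KS}. For affine $V$ the ring $\cD(V)$ is
noetherian. Taking sections is an exact equivalence from coherent
$\cD|_V$-modules to finitely generated $\cD(V)$-modules. A coherent module $F$
is the same thing as a compatible system of coherent $\cD/\fm^n$-modules
$F/\fm^nF$.

We call a left $\cD$-module \emph{admissible} if it is coherent and supported
on $Z$. In that case each local section of $F/\fm^nF$ is killed by a power of
$J$. So $F$ is naturally a module over $\hO\langle\partial\rangle[[\hbar]]$,
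where $\hO\langle\partial\rangle$ denotes the differential operators with
coefficients in $\hO$. Every $\cD$-linear map of admissible modules is linear
over this ring.

Let $C(F)$ be the total \v{C}ech complex of the de Rham complex
$\Omega_P^{\bullet}\otimes F$ for the cover $\{V_i\}$. It is an exact functor
of $F$. We write $\HH(F)$ for the direct sum of its cohomology groups.

\begin{lemma}\label{finite}
If $F$ is admissible on $P$, then $\HH(F)$ is a finitely generated $S$-module.
\end{lemma}

\begin{proof}
If $\fm F=0$, then $F$ is a coherent $\cD_P$-module. Since $P$ is projective,
$\HH(F)$ is finite-dimensional \cite[Theorem 2.5.1]{HTT}. In general, the
homology sheaves of the Koszul complex of $(t,\hbar)$ on $F$ are of this kind.
So $C(F)\otimes^{\mathbf{L}}_S\C$ has finite-dimensional cohomology. Since
$C(F)$ is a bounded complex of $\fm$-adically complete modules, the derived
Nakayama lemma shows that its cohomology is finitely generated.
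\end{proof}

\subsection{The module $L(\alpha)$}

For a chart $\alpha$ on $V$, define
\[
U(\alpha)=\varprojlim_n\;
\hO\langle\partial\rangle[\hbar]\Big/
\Bigl(\fm^n+\sum\nolimits_i\hO\langle\partial\rangle[\hbar]\,
(\hbar\partial_i-a_i)\Bigr),
\]
and let $e$ be the class of $1$. Because the $a_i$ generate $I$, the term with
$n=1$ is $\cD_P\otimes_{\cO_P}\cO_Z$. So $U(\alpha)$ is admissible on $V$. It
is the universal admissible module with a section $e$ such that
\begin{equation}\label{exp}
\hbar\,\partial_ie=a_ie\qquad(i=1,\ldots,N),
\end{equation}
and it does not depend on the coordinates. One may think of $e$ as
$\exp(\Phi/\hbar)$, where $d\Phi=\alpha$.

\begin{definition}
$L(\alpha)$ is the quotient of $U(\alpha)$ by its $\hbar$-power torsion.
\end{definition}

\subsection{Continuation in a parameter}

If $\alpha'=\alpha+dh$, we would like to identify the generator of
$L(\alpha')$ with $\exp(h/\hbar)e$. This series need not converge. We shall
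introduce a parameter $u$, sum the series $\exp(uh/\hbar)e$ in closed form,
and set $u=1$. The next lemma justifies the last step.

Let $R=\hO(V)$. Let $\Theta\in R[u]$ be a polynomial such that $\Theta(0)=1$
and $\Theta(1)$ is a unit. Let $\tilde R$ be the $J$-adic completion of
$R[u,\Theta^{-1}]$. We have an expansion map $\tilde R\rightarrow R[[u]]$ and
an evaluation map $\tilde R\rightarrow R$ at $u=1$. Both commute with the
$\partial_i$.

\begin{lemma}\label{cont}
Let $F$ be the module of sections of an admissible module on $V$ without
$\hbar$-torsion. Let $e\in F$ and
$Q\in\tilde R\langle\partial\rangle[[\hbar]]$. If $Qe=0$ in
$F[\hbar^{-1}][[u]]$, then $Q|_{u=1}e=0$ in $F$.
\end{lemma}

\begin{proof}
Since $F$ has no $\hbar$-torsion, $Qe=0$ in $F[[u]]$, and hence in $F_n[[u]]$,
where $F_n=F/\fm^nF$. Every element of $F_n[u,\Theta^{-1}]$ is killed by a
power of $J$, so $\tilde R\langle\partial\rangle[[\hbar]]$ acts on this
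module. The maps
\[
F_n[[u]]\longleftarrow F_n[u,\Theta^{-1}]\overset{u=1}{\longrightarrow}F_n
\]
are compatible with the actions. The left one is injective, because $F_n[u]$
injects into $F_n[[u]]$ and $\Theta$ acts invertibly on the latter. So
$Q|_{u=1}e=0$ in $F_n$ for every $n$.
\end{proof}

\section{Patching}\label{patch}

\subsection{A Gaussian formula}

We use the formal Gaussian calculus familiar from the method of stationary
phase. Let $\alpha=\sum a_i\,dz_i$ be closed, with Hessian $H$. For a
multi-index $\gamma\neq0$, the symbol $\partial^\gamma\Phi$ has an evident
meaning in terms of the $a_i=\partial_i\Phi$. In new variables
$w_1,\ldots,w_N$, put
\[
\rho(w)=\sum\nolimits_{|\gamma|\geq3}\partial^\gamma\Phi\;
\frac{w^\gamma}{\gamma!}.
\]
For a symmetric matrix $C$ and a power series $\Psi(w)$, put
\[
\langle\Psi\rangle_C=
\exp\Bigl(\frac\hbar2\sum C_{ij}
\frac{\partial^2}{\partial w_i\partial w_j}\Bigr)\Psi\,\Big|_{w=0}.
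\]
If $q$ is symmetric and $1+qH$ is invertible, define
\[
G(\alpha,q)=\Bigl\langle\exp(-\rho(w)/\hbar)\,
\exp\bigl(\textstyle\sum w_i\partial_i\bigr)\Bigr\rangle_{C},
\qquad C=(1+qH)^{-1}q .
\]
Here all functions are written to the left of the $\partial_i$.

A term of degree $d$ in $w$ contains at most $d/3$ factors $\rho/\hbar$. So it
contributes only powers $\hbar^k$ with $k\geq d/2-d/3=d/6$. Therefore
$G(\alpha,q)$ is a power series in $\hbar$. Each of its coefficients is a
differential operator of finite order, polynomial in $C$ and the
$\partial^\gamma\Phi$.

\begin{lemma}\label{gauss}
Let $\alpha$ and $q$ have coefficients in $R[u]$, with $q$ divisible by $u$.
Let $F$ be as in Lemma \ref{cont}, and let $e\in F[\hbar^{-1}][[u]]$ satisfy
\eqref{exp}. Then
\[
\exp\Bigl(\frac{q(a,a)}{2\hbar}\Bigr)e=\det(1+qH)^{-1/2}\,G(\alpha,q)\,e,
\]
where the square root is the power series in $u$ with constant term $1$.
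\end{lemma}

\begin{proof}
By \eqref{exp} and Taylor's formula,
\[
\exp\bigl(\textstyle\sum w_i\partial_i\bigr)e=
\exp\Bigl(\bigl(\textstyle\sum w_ia_i+\frac12H(w,w)+\rho(w)\bigr)/\hbar\Bigr)e.
\]
So
\[
\exp\bigl(\textstyle\sum w_ia_i/\hbar\bigr)e=
\exp\bigl(-H(w,w)/2\hbar\bigr)\exp(-\rho(w)/\hbar)
\exp\bigl(\textstyle\sum w_i\partial_i\bigr)e .
\]
Apply $\langle\ \rangle_q$, which converges $u$-adically. The left side
becomes $\exp(q(a,a)/2\hbar)e$. On the right side use
\[
\bigl\langle\exp(-H(w,w)/2\hbar)\,\Psi\bigr\rangle_q=
\det(1+qH)^{-1/2}\langle\Psi\rangle_{(1+qH)^{-1}q}.
\]
This is an identity of formal power series in the entries of $q$. It suffices
to check it when $\Psi$ is a monomial, $\hbar>0$, $H$ is real, and $q$ is
small and positive definite. In that case $\langle\ \rangle_q$ is the
expectation for the Gaussian measure of covariance $\hbar q$, and the identity
follows from $(q^{-1}+H)^{-1}=(1+qH)^{-1}q$.
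\end{proof}

\subsection{The transition maps}

Let $\alpha$ and $\alpha'=\alpha+dh$ be charts on $V$, with
$h=\frac12q(a,a)$. Let $\delta$ be a square root of $\Delta(\alpha,\alpha')$
on $Z_{red}\cap V$. By Hensel's lemma it lifts uniquely to a square root
$\tilde\delta\in R$ of $\det(1+qH)$.

\begin{proposition}\label{glue}
i) There is a unique $\cD$-linear map
\[
\Gamma(\alpha,h,\delta):L(\alpha')\rightarrow L(\alpha),\qquad
e'\mapsto\tilde\delta^{-1}G(\alpha,q)\,e .
\]

ii) This map depends neither on $q$ nor on the coordinates. If
$\alpha''=\alpha'+dh'$ is a third chart, with $h'\in I^2$, and
$\delta'^2=\Delta(\alpha',\alpha'')$, then
\[
\Gamma(\alpha,h,\delta)\circ\Gamma(\alpha',h',\delta')=
\Gamma(\alpha,h+h',\delta\delta').
\]
In particular these maps are isomorphisms.
\end{proposition}

\begin{proof}
i) Put $\Delta_1=\det(1+uqH)$ and $G_1=G(\alpha,uq)$. By Lemma \ref{gauss},
\[
e_u:=\exp(uh/\hbar)\,e=\Delta_1^{-1/2}G_1e .
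\]
This series satisfies \eqref{exp} for the form $\alpha_u=\alpha+u\,dh$. That
is,
\[
\Bigl(\hbar\partial_i-\hbar\frac{\partial_i\Delta_1}{2\Delta_1}
-a_i-u\,\partial_ih\Bigr)G_1e=0 .
\]
By Lemma \ref{cont} with $\Theta=\Delta_1$, the same equation holds at $u=1$.
It then says that $\tilde\delta^{-1}G(\alpha,q)e$ satisfies \eqref{exp} for
$\alpha'$. We obtain a map $U(\alpha')\rightarrow L(\alpha)$, and it kills the
$\hbar$-power torsion.

ii) We prove the displayed formula for arbitrary choices of the three matrices
$q,q',q''$ and of the three coordinate systems. The independence of choices is
then the case $h'=0$, $q'=0$, $\delta'=1$.

Let $a_u$ and $H_u$ be the coefficients and the Hessian of $\alpha_u$ in the
second coordinate system. Put $h'_u=\frac12q'(a_u,a_u)$. This is a polynomial
in $u$ with coefficients in $I^2$, and $h'_1=h'$. In the third coordinate
system, choose a symmetric matrix $q''_u$ over $R[u]$, divisible by $u$, with
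\[
\tfrac12q''_u(a,a)=uh+uh'_u .
\]
After adding $u(q''-q''_1)$ to it, we may assume that $q''_1=q''$. Put
\begin{align*}
\Delta_2&=\det(1+uq'H_u), & G_2&=G(\alpha_u,uq'),\\
\Delta_3&=\det(1+q''_uH), & G_3&=G(\alpha,q''_u).
\end{align*}
Applying Lemma \ref{gauss} to $e_u$ and to $e$, we find
\begin{equation}\label{three}
\Delta_2^{-1/2}G_2\,\Delta_1^{-1/2}G_1e=
\exp\bigl((uh+uh'_u)/\hbar\bigr)e=\Delta_3^{-1/2}G_3e .
\end{equation}

At a closed point $x\in Z\cap V$, formula \eqref{ratio} gives
$\Delta_3=\Delta_1\Delta_2$ for all but finitely many values of $u$, hence for
all $u$. So the coefficients of $\Delta_3-\Delta_1\Delta_2$ lie in $\sqrt J$.
Take $\Theta=\Delta_1\Delta_2\Delta_3$. Then $\Delta_3/\Delta_1\Delta_2$ has a
unique square root $\varepsilon\in\tilde R$ congruent to $1$ modulo $\sqrt J$.
Its expansion in $u$ has constant term $1$. Let $G_2'$ be obtained from $G_2$
by substituting $\partial_i-\partial_i\Delta_1/2\Delta_1$ for $\partial_i$.
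Then \eqref{three} becomes
\[
(\varepsilon\,G_2'G_1-G_3)\,e=0 .
\]
By Lemma \ref{cont} this holds at $u=1$. There $\varepsilon$ is the lift of
$\delta\delta'$ divided by the product of the lifts of $\delta$ and $\delta'$.
So we have obtained the required formula.
\end{proof}

By Propositions \ref{atlas} and \ref{glue}, the isomorphisms
$\Gamma(\alpha_i,h_{ij},\delta_{ij})$ satisfy the cocycle condition. They
patch the $L(\alpha_i)$ into an admissible module
\[
L
\]
on $P$, without $\hbar$-torsion. We write $e_i$ for its generator on $V_i$.

\section{The upper bound}\label{bound}

From now on we assume the hypothesis of Theorem \ref{main}ii). The ideal
\[
I'=\bigcup\nolimits_k(I:t^k)
\]
then defines a finite flat scheme of degree $\ell$ over $\C[[t]]$. So $I'+(t)$
defines a subscheme $W\subseteq Z$ of length $\ell$.

\begin{proposition}\label{upper}
There is a constant $c$ such that, for all $n\geq1$,
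\[
\dim_K\HH(L/t^nL)[\hbar^{-1}]\leq n\ell+c .
\]
\end{proposition}

\begin{proof}
Let $F$ be the quotient of $L/\hbar L$ by its $t$-power torsion. By
\eqref{exp}, the generator $e_i$ is killed by $I$ in $L/\hbar L$, and hence by
$I'$ in $F$. So $F/tF$ is locally a quotient of $\cD_P\otimes_{\cO_P}\cO_W$.
It is therefore an iterated extension of at most $\ell$ delta-modules at
points, each of which has one-dimensional de Rham cohomology. Using Lemma
\ref{finite} we get
\[
\rk_S\HH(L)\leq\rk_{\C[[t]]}\HH(L/\hbar L)=\rk_{\C[[t]]}\HH(F)
\leq\dim_{\C}\HH(F/tF)\leq\ell .
\]
The first two inequalities hold because $\hbar$ is injective on $L$ and $t$ is
injective on $F$. The equality holds because the kernel of
$L/\hbar L\rightarrow F$ is killed by a power of $t$.

The ring $S[\hbar^{-1}]$ is a principal ideal domain, and its quotient by $t$
is $K$. So the cohomology of the cone of $t^n$ on $C(L)[\hbar^{-1}]$ has
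$K$-dimension at most $n\ell+O(1)$. The cone of $t^n$ on $L$ has two homology
sheaves, namely $L/t^nL$ and the kernel of $t^n$. By coherence the kernel is
independent of $n$ for large $n$. By Lemma \ref{finite} its cohomology becomes
finite-dimensional over $K$ when $\hbar$ is inverted. The proposition follows.
\end{proof}

\section{Monodromy on the central fiber}\label{mono}

\subsection{The theorems of Sabbah and A'Campo}

A \emph{connection} on a $K$-vector space is a $\C$-linear operator $\theta$
such that
\[
\theta(gm)=\hbar\,\frac{dg}{d\hbar}\,m+g\,\theta(m)\qquad(g\in K).
\]
Finite-dimensional regular singular connections are classified by their
monodromy $T$. We call such a connection \emph{good} if the eigenvalues of $T$
are roots of unity. Good connections are stable under subobjects, quotients
and extensions. If $C$ is a bounded complex with a connection, and its
cohomology is good, put
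\[
\Lambda_k(C)=\sum\nolimits_j(-1)^j\tr\bigl(T^k\,|\,H^j(C)\bigr).
\]
This number is additive in short exact sequences, and
\begin{equation}\label{trace}
|\Lambda_k(C)|\leq\sum\nolimits_j\dim_KH^j(C).
\end{equation}

We use the following two results.

\begin{description}
\item[Sabbah \cite{Sa}, \cite{SS}] Let $f$ be a regular function on a smooth
affine variety $V$, with no critical value other than $0$. Give the complex
\begin{equation}\label{twisted}
\bigl(\Omega^{\bullet}(V)((\hbar)),\;d+\hbar^{-1}df\wedge\bigr)
\end{equation}
the connection $\hbar\partial_\hbar-f/\hbar$. Its $j$-th cohomology is the
regular singular connection attached to the vanishing cohomology
$\HH^{j-1}(f^{-1}(0),\phi_f\C)$ with its monodromy. In particular it is good.

\item[A'Campo \cite{A1}, \cite{A2}] If a germ of a holomorphic function
vanishes to order greater than $k\geq1$, then the $k$-th power of its Milnor
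monodromy has Lefschetz number zero. The singularity need not be isolated.
\end{description}

The stalk of $\phi_f\C$ at a critical point $x$ is the reduced cohomology of
the Milnor fiber. Let $m_k(x)$ be $1$ minus the Lefschetz number of $T^k$ on
that fiber. The Euler characteristic of an algebraically constructible complex
is the integral of its stalkwise Euler characteristics. Apply this to each
generalized eigensheaf of $T$ on $\phi_f\C$. We find that the number
$\Lambda_k$ of \eqref{twisted} is the integral of $m_k$ over the critical set,
with respect to $\chi$.

By A'Campo's theorem, $m_1(x)=1$. To compute $m_2(x)$, let $r$ be the rank of
the Hessian at $x$. In analytic coordinates, $f$ is a sum of $r$ squares and a
function of the other variables that vanishes to order at least $3$. The
number $m_2$ is multiplicative for such sums, by the Thom--Sebastiani theorem.
It is $-1$ for a square. It is $1$ for the last summand, by A'Campo's theorem,
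or trivially if that summand is zero. So for the functions $f_i$ of
Proposition \ref{atlas},
\begin{equation}\label{local}
m_1(x)=1,\qquad m_2(x)=(-1)^{N-\dim T_xZ}.
\end{equation}

\subsection{The connection on $L/tL$}

Put
\[
E=(L/tL)[\hbar^{-1}],
\]
and let $L_0\subseteq E$ be the image of $L$. We write $\bar e_i$ for the
image of $e_i$.

\begin{proposition}\label{central}
i) There is a connection $\theta$ on the sheaf $E$ that commutes with
$\hO_0\langle\partial\rangle$.

ii) The cohomology of $C(E)$ is good, and
\[
\Lambda_1(C(E))=\chi(Z^+)+\chi(Z^-),\qquad
\Lambda_2(C(E))=(-1)^N\bigl(\chi(Z^+)-\chi(Z^-)\bigr).
\]
\end{proposition}

\begin{proof}
i) Let $V$ be an affine open subset of some $V_i$. Write $f=f_i$,
$\bar e=\bar e_i$ and $D=\cD_P(V)$. By Proposition \ref{atlas}iii),
\[
E(V)=D((\hbar))\Big/\sum\nolimits_kD((\hbar))\,\xi_k,\qquad
\xi_k=\partial_k-\hbar^{-1}\partial_kf .
\]
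Define $\theta$ on $D((\hbar))$ by
\[
\theta(Q)=\hbar\,\frac{\partial Q}{\partial\hbar}-\hbar^{-1}Qf .
\]
It commutes with left multiplication by $D$, and a direct computation gives
$\theta(Q\xi_k)=\theta(Q)\xi_k$. So $\theta$ descends to $E(V)$, where
$\theta\bar e=-\hbar^{-1}f\bar e$. The operator $\hbar\theta$ is
$\cO_P$-linear and preserves each $\hbar^nL_0$. Therefore it is
$\hO_0$-linear.

We check that these local connections agree. On $V_i\cap V_j$ write
$h=f_j-f_i=\frac12q(a,a)$, where $a=(\partial_kf)$, and put $G_u=G(df,uq)$. By
Lemma \ref{gauss}, $G_u\bar e$ is the product of $\exp(uh/\hbar)\bar e$ and a
factor independent of $\hbar$. Hence
$\theta(G_u\bar e)=-\hbar^{-1}(f+uh)G_u\bar e$. In other words,
\[
\Bigl(\hbar^2\frac{\partial G_u}{\partial\hbar}-G_uf+(f+uh)G_u\Bigr)\bar e=0 .
\]
By Lemma \ref{cont}, applied to $L_0$, this holds at $u=1$. So the connection
defined on $V_i$ satisfies $\theta\bar e_j=-\hbar^{-1}f_j\bar e_j$, as
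required.

ii) The Koszul complex of right multiplication by the commuting operators
$\xi_k$ on $D[\hbar^{\pm1}]$ is the Spencer resolution of a line bundle with
flat connection. The ring $D((\hbar))$ is flat over $D[\hbar^{\pm1}]$, because
$D[[\hbar]]$ is the completion of the noetherian ring $D[\hbar]$ at a central
element. So the Koszul complex of the $\xi_k$ on $D((\hbar))$ resolves $E(V)$,
compatibly with $\theta$.

The de Rham complex of the left module $D((\hbar))$ has cohomology only in
degree $N$, where it is
\[
D((\hbar))\Big/\sum\nolimits_k\partial_kD((\hbar))=\cO_P(V)((\hbar)).
\]
On this quotient, right multiplication by $\xi_k$ is
$-(\partial_k+\hbar^{-1}\partial_kf)$, and $\theta$ is
$\hbar\partial_\hbar-f/\hbar$. Hence the de Rham complex of $E(V)$ is
quasi-isomorphic to \eqref{twisted}, compatibly with the connections.

Apply this to every intersection $V$ of the sets $V_i$. It follows that
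$C(E)$ has good cohomology. The two formulas follow from \eqref{local} by
additivity and inclusion--exclusion.
\end{proof}

\section{Proof of the theorem}\label{end}

\subsection{The truncations as twists}

Write
\[
\alpha_i=df_i+\beta_i,\qquad h_{ij}=f_j-f_i+k_{ij},
\]
so that $\beta_i$ and $k_{ij}$ are divisible by $t$. The $\beta_i$ are closed,
the $k_{ij}$ form a cocycle, and $\beta_j-\beta_i=dk_{ij}$.

For $\lambda\in K$ and $n\geq1$ we define a $\cD_P$-module $E_n(\lambda)$. On
$V_i$ it is $E[t]/t^n$, with a vector field $v$ acting as
$v+\lambda\beta_i(v)$. The copy on $V_j$ is identified with the copy on $V_i$
through multiplication by $\exp(\lambda k_{ij})$, which is a finite sum modulo
$t^n$.

\begin{lemma}\label{twist}
$(L/t^nL)[\hbar^{-1}]\cong E_n(\hbar^{-1})$.
\end{lemma}

\begin{proof}
On $V_i$, consider the subsheaf
\[
F=\bigoplus\nolimits_{p<n}(t/\hbar)^pL_0\subseteq E_n(\hbar^{-1}).
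\]
It is stable under $t$ and under the twisted action of vector fields. It has a
finite filtration with quotients $L_0$. So it is an admissible module without
$\hbar$-torsion. For the twisted action, $\bar e_i$ satisfies \eqref{exp} for
the chart $\alpha_i$. We obtain a map
\[
\iota_i:(L/t^nL)[\hbar^{-1}]\big|_{V_i}\rightarrow E[t]/t^n,\qquad
e_i\mapsto\bar e_i .
\]
It is an isomorphism modulo $t$, and its target is flat over $\C[t]/t^n$. So
it is an isomorphism.

It remains to show that $\iota_i(e_j)=\exp(k_{ij}/\hbar)\bar e_j$. Write
$h_{ij}=\frac12q(a,a)$ in terms of the coefficients of $\alpha_i$, and put
$\Delta_1=\det(1+uqH)$. Let $q_0$ and $\Delta_0$ be the values of $q$ and
$\Delta_1$ at $t=0$. By Lemma \ref{gauss},
\[
\Delta_1^{-1/2}\,G(\alpha_i,uq)*\bar e_i=\exp(uh_{ij}/\hbar)\,\bar e_i
=\exp(uk_{ij}/\hbar)\,\Delta_0^{-1/2}\,G(df_i,uq_0)\,\bar e_i ,
\]
where $*$ is the twisted action. We rewrite the right side in terms of the
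twisted action by substituting $v-\beta_i(v)/\hbar$ for each coordinate vector
field $v$. Every negative power of $\hbar$ on that side comes with an equal or
higher power of $t$, and we discard all multiples of $t^n$.

Take $\Theta=\Delta_0\Delta_1$. Since $\Delta_1/\Delta_0\equiv1$ modulo $t$,
its square root lies in $\tilde R$. So after multiplication by
$\hbar^n\Delta_1^{1/2}$, the equality of the outer terms has the form required
by Lemma \ref{cont} for the module $F$. Its value at $u=1$ is the desired
equality.
\end{proof}

\subsection{Conclusion}

The twist in Lemma \ref{twist} depends on $\hbar$, so $\theta$ need not act on
$E_n(\hbar^{-1})$. We remove this dependence by semicontinuity.

\begin{proof}[Proof of Theorem \ref{main}]
Only ii) has to be proved. Fix $n$. On each intersection of the $V_i$, use the
description of $E_n(\lambda)$ given by the smallest index. This identifies
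$C(E_n(\lambda))$, as a graded space, with $C(E)[t]/t^n$. Its differential is
a polynomial in $\lambda$ and reduces to that of $C(E)$ modulo $t$.

Regarding $\lambda$ as an indeterminate, we get a bounded complex of free
$K[\lambda]$-modules. It has a filtration with $n$ quotients
$C(E)\otimes_KK[\lambda]$. By Proposition \ref{central}ii), its cohomology is
finitely generated over $K[\lambda]$. So the function
\[
\lambda\mapsto\dim_K\HH(E_n(\lambda))
\]
takes its minimum value at all but finitely many $\lambda\in K$. Choose a
\emph{complex number} $\lambda$ at which it does so. By Lemma \ref{twist} and
Proposition \ref{upper},
\[
\dim_K\HH(E_n(\lambda))\leq\dim_K\HH(E_n(\hbar^{-1}))\leq n\ell+c .
\]

Now $\lambda\beta_i$ and $\lambda k_{ij}$ do not involve $\hbar$. So by
Proposition \ref{central}i), the $t$-linear extension of $\theta$ is a
connection on the complex $C(E_n(\lambda))$. It preserves the filtration by
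powers of $t$, and each of the $n$ quotients is $C(E)$ with its connection.
By additivity and \eqref{trace},
\[
n\,|\Lambda_k(C(E))|=|\Lambda_k(C(E_n(\lambda)))|\leq n\ell+c .
\]
Since $n$ is arbitrary, $|\Lambda_k(C(E))|\leq\ell$ for every $k$. For $k=1$
and $k=2$, Proposition \ref{central}ii) gives
\[
|\chi(Z^+)+\chi(Z^-)|\leq\ell,\qquad|\chi(Z^+)-\chi(Z^-)|\leq\ell .
\]
The larger of the two left sides is $|\chi(Z^+)|+|\chi(Z^-)|$.
\end{proof}

\section{Relation with the virtual number}

\subsection{A gradient scheme with virtual number zero}

The following example shows that, for a projective gradient scheme, the
virtual number may vanish while the Euler characteristic does not. Pull back
the function
\[
x^2+y^2+z^3
\]
to the blow-up of $\C^3$ at the origin. Its critical scheme $Z$ is supported
on the whole exceptional plane, so $\chi(Z)=3$. Behrend's function at a point
of $Z$ is $-1$ plus the Euler characteristic of the Milnor fiber there
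\cite{Be}. Since the blow-up is proper, these Euler characteristics integrate
to that of the Milnor fiber of $x^2+y^2+z^3$, which is $3$. So the virtual
number is $-3+3=0$.

\subsection{Families that survive as families}

A finite gradient scheme is a local complete intersection, and its virtual
number is its length. So in Theorem \ref{main}ii), $\ell$ is the virtual
number of $Z$, by deformation invariance. We obtain:

\begin{corollary}
If the virtual number of $Z$ is less than $|\chi(Z^+)|+|\chi(Z^-)|$, then
$Z_b$ has positive dimension for all $b$ near $0$.
\end{corollary}

\subsection{Lines on quintics}

The Hilbert scheme of lines on a general quintic threefold is finite of length
$2875$. So on \emph{every} smooth quintic threefold,
\[
\sum\nolimits_Z\bigl(|\chi(Z^+)|+|\chi(Z^-)|\bigr)\leq2875,
\]
where $Z$ runs over the connected components of the Hilbert scheme of lines.

Equality can hold when there are infinitely many lines. A general member of
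the Dwork pencil has $375$ isolated lines and two families parametrized by
smooth curves of genus $626$ \cite{Mu}, and $375+2\cdot1250=2875$.

The inequality can also be strict. On the Fermat quintic the Hilbert scheme is
non-reduced, with two-dimensional tangent spaces. Its support is a connected
union of $50$ curves of genus $6$, meeting in pairs at $375$ points \cite{AK}.
The left side is then $|50\cdot(-10)-375|=875$.

\end{document}
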